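# The Private Key Capacity Region for Three Terminals Is Uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Three terminals observe the components of a discrete memoryless multiple source and may communicate publicly without restriction. Two pairs of terminals each seek a private key, concealed from the terminal outside the pair. Ye and Narayan asked for the rates at which such keys can be generated together, with or without a secret key common to all three terminals. We prove that no algorithm approximates the largest common rate of two private keys to within any fixed number of bits, even for sources with strictly positive rational probabilities. Hence the capacity region has no single-letter or finite-letter characterization, and no effective family of outer bounds is complete. With earlier results, this determines exactly which three-terminal problems of this kind have computable capacity regions: those with at most one private key.

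## I. Introduction

Maurer [1] and Ahlswede and Csiszár [2] showed that terminals with correlated observations can agree on a secret by talking in public. When the eavesdropper sees only the communication, the theory of a *single* key is complete. Csiszár and Narayan [3], [4] found single-letter formulas, for any number of terminals, for the largest rate of a secret key (SK) and of a private key (PK). A PK must also be concealed from specified terminals.

A network usually needs several keys at once, one for each group of users. Ye and Narayan initiated the study of this problem for three terminals. In [5] they gave inner and outer bounds for two PKs, which agree for special sources. In [6] they did the same for one SK and one PK. They also posed the general problem, with an SK and a PK for every group, and singled out its three-terminal case, the (SK, 3-PK)-capacity region. Zhang, Lai, Liang and Wang [7] later proved that the outer bound of [6] for one SK and one PK is always tight, and other models with several keys have been solved in special cases (e.g., [8]). To our knowledge, the regions for two or three PKs have remained open.

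In this paper we show that these regions cannot be computed, even approximately. The model has no memory, no wiretapped side information and no limit on communication, and each key alone has a conditional mutual information as its capacity. The difficulty comes entirely from asking for two keys together.

Earlier undecidability theorems in this area concern the solvability of network coding problems and conditional independence implication [9], [10], and membership in the almost entropic cone [11]. These are exact decision problems with an unbounded number of variables. Uncomputability with a gap is known for channels with memory [12]. Our result has a gap, three terminals and an i.i.d. source.

There are two main technical results. The first is a converse for a simple family of sources. It shows that any protocol which gives one key nearly its full rate must, in effect, confine a source sequence to a set on which a prescribed function is affine. It uses the theorem of Gowers, Green, Manners and Tao on Marton's conjecture [13], [14]. The second shows that the exponential size of such sets is uncomputable. It uses the undecidability theorem of Bowen, Chapman, Lubotzky and Vidick [15], [16].

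## II. Statement of Results

Terminals $\mathcal X,\mathcal Y,\mathcal Z$ observe $X^n,Y^n,Z^n$, which are $n$ i.i.d. repetitions of finite-valued random variables (rvs) $X,Y,Z$. They broadcast over a noiseless public channel in any number of rounds. Each message is a function of the sender's observation and of the earlier messages, and $\mathbf F$ denotes all the messages. Logarithms are binary, $h$ is the binary entropy function, and $[n]=\{1,\dots,n\}$.

Functions $K_1,K_2$ of $(X^n,Y^n,Z^n)$, with ranges $\mathcal K_1,\mathcal K_2$, form an *$\varepsilon$-PK pair* if:

- $K_1$ can be recovered from each of $(X^n,\mathbf F)$ and $(Y^n,\mathbf F)$ with error probability at most $\varepsilon$, and $I(K_1\wedge \mathbf F,Z^n)\le n\varepsilon$;
- $K_2$ can be so recovered from each of $(X^n,\mathbf F)$ and $(Z^n,\mathbf F)$, and $I(K_2\wedge \mathbf F,Y^n)\le n\varepsilon$;
- $H(K_i)\ge\log|\mathcal K_i|-n\varepsilon$ for $i=1,2$.

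**Definition 1:** A pair $(R_1,R_2)$ of nonnegative numbers is *achievable* if, for every $\varepsilon>0$ and all large $n$, some communication yields an $\varepsilon$-PK pair with $H(K_i)\ge n(R_i-\varepsilon)$, $i=1,2$. The achievable pairs form the *PK-capacity region* $\mathcal C_{PK}$. We put
$$C_{\rm sym}=\max\{R:(R,R)\in\mathcal C_{PK}\}.$$

*Remarks:*

1. The largest values of $R_1$ and $R_2$ are $I(X\wedge Y|Z)$ and $I(X\wedge Z|Y)$, respectively [2], [3].

2. By Fano's inequality, an achievable pair admits a sequence of protocols with
$$\begin{gathered}H(K_1|Y^n,\mathbf F),\ \ H(K_2|X^n,\mathbf F),\ \ H(K_2|Z^n,\mathbf F)=o(n),\\ H(K_1|Z^n,\mathbf F)\ge nR_1-o(n),\qquad H(K_2|Y^n,\mathbf F)\ge nR_2-o(n).\end{gathered}\tag{1}$$
Our converses use only (1). These relations also hold if private randomization is allowed, because given its observation and $\mathbf F$, a terminal's randomness is independent of the other terminals' data. Our achievability results hold with strong secrecy. Thus neither convention affects the theorems.

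3. Treating $j$ repetitions of a source as one letter multiplies $\mathcal C_{PK}$ by $j$.

**Theorem 1** (*Uncomputability*): There is an algorithm that maps a Turing machine $\mathsf M$ to a strictly positive rational pmf $P_{XYZ}$ and an integer $\nu$ such that
$$C_{\rm sym}\ge\nu+1\ \text{ if }\mathsf M\text{ halts},\qquad C_{\rm sym}\le\nu\ \text{ otherwise}.$$

By Remark 3, the gap of one bit can be replaced by any constant. Call a capacity region *computable* if an algorithm approximates it to any requested Hausdorff distance, given a rational source pmf.

**Corollary 1:** Prescribe any subset of the four keys of [6], namely the SK and the three pairwise PKs. The capacity region is computable if and only if the subset contains at most one PK. In particular, the (SK, 3-PK)-capacity region is not computable.

**Corollary 2:** For any number of terminals, prescribe groups, each of which seeks a key concealed from the terminals outside it. If two of the groups intersect and neither contains the other, the capacity region is not computable.

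**Corollary 3:** No algorithm, given a rational pmf and a rational rate pair, halts exactly when the pair is not achievable. In particular, $\mathcal C_{PK}$ has no finite-letter characterization.

Here a *finite-letter characterization* says that a pair is achievable exactly when some joint pmf of source letters and auxiliary rvs satisfies a finite list of equations and non-strict inequalities. These involve the rates and computable continuous functions of the pmf, such as entropies. The list, the number of letters and the auxiliary alphabet sizes may be any computable functions of the source.

We now describe the sources behind Theorem 1. Let $N\ge3$ be odd and squarefree, let $D\subseteq\mathbb Z_N$ be nonempty, and let $\psi:D\to\mathbb Z_N$. For $k\ge1$, take independent uniform rvs
$$W\in D,\qquad T=(T^{(1)},\dots,T^{(k)})\in\mathbb Z_N^k,\qquad J\in[k],\qquad S\in\mathbb Z_N,$$
and set
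$$X=(J,T,S),\qquad Y=(T,W),\qquad Z=\big(J,\ T^{(J)}+W,\ S+\psi(W)\big).\tag{2}$$
Any two of $X,Y,Z$ determine the third. The single-key capacities are $(k-1)\log N+\log|D|$ and $\log kN$.

**Definition 2:** Let $\psi$ act on sequences coordinatewise. A set $\mathcal A\subseteq D^n$ is *flat* if there are $L\in\mathbb Z_N^{n\times n}$ and $c\in\mathbb Z_N^n$ with $\psi(w)=Lw+c$ for all $w\in\mathcal A$. Put
$$\alpha(\psi)=\sup_n\ \max_{\mathcal A\subseteq D^n\text{ flat}}\ \frac1n\log|\mathcal A|.$$

**Theorem 2** (*Inner and outer bounds for the source (2)*):

(a) If, for some $n$, $D^n$ can be partitioned into flat sets of size $2^{n\rho}$, then $\big((k-1)\log N+\rho,\ \log kN\big)\in\mathcal C_{PK}$.

(b) From $N$ and a rational $\eta>0$ one can compute $k$ and a rational $\delta>0$ such that every $(R_1,R_2)\in\mathcal C_{PK}$ with $R_2>\log kN-\delta$ satisfies
$$R_1\le(k-1)\log N+\alpha(\psi)+\eta .$$

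*Example 1:* Let $D=\mathbb Z_3$ and $\psi(w)=w^2$. On a flat set each $w_i^2$ equals a polynomial of degree at most one, so every $\mathbb Z_3$-valued function on the set is a multilinear polynomial. A flat set therefore has at most $2^n$ points, and $\alpha(\psi)\le1$. For $k\ge2$, $Y$ and $Z$ have no nonconstant common function, and the outer bound of [5] is the rectangle with corner $(k\log3,\ \log 3k)$. By Theorem 2(b), for a suitable $k$, the largest $R_1$ at $R_2=\log3k$ falls short of this corner by at least $\log(3/2)-\eta$.

**Theorem 3** (*Flat sets*): There is an algorithm that maps a Turing machine $\mathsf M$ to $(N,D,\psi)$ and a rational $\gamma>0$ such that:

(a) if $\mathsf M$ halts, then for some $n$, $D^n$ can be partitioned into flat sets of size $2^{2n}$;

(b) otherwise, $\alpha(\psi)\le2-\gamma$.

## III. Proof of Theorem 2

### A. Achievability

**Lemma 1:** For any source and any $n$, let $F,U$ be functions of $Y^n$, and let $V$ be a function of $(Z^n,F)$. Then the pair given by
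$$nR_1=\big[H(U|Z^n,F)-H(U|X^n,F)\big]^+,\qquad nR_2=\big[H(V|Y^n)-H(V|X^n,F)\big]^+$$
is achievable.

*Proof:* Use many blocks of length $n$. Terminal $\mathcal Y$ announces every $F$, and a Slepian–Wolf index of the $U$'s at rate just above $H(U|X^n,F)$ per block. Terminal $\mathcal Z$ announces such an index of the $V$'s at rate just above $H(V|X^n,F)$. Terminal $\mathcal X$ decodes both sequences. Each key is then extracted by privacy amplification, as in [2], [17]. The two extractions do not interfere, because a terminal learns nothing from its own messages. ∎

For Theorem 2(a), let $F$ name the flat set containing $W^n$, and let $(L,c)$ be its affine map. Write $Z^n=(J^n,z',z'')$, and let $x'=(T_i^{(J_i)})_{i\le n}$. Take $U=T^n$ and
$$V=(J^n,\ z''-Lz')=(J^n,\ S^n-Lx'+c).\tag{3}$$
Applying one linear map at two terminals in this way goes back to Körner and Marton [18].

Both $U$ and $V$ are functions of $(X^n,F)$, and $H(V|Y^n)=n\log kN$. Since $Z$ is independent of $W$, and $(T,Z)$ determines $W$,
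$$H(U|Z^n,F)=H(W^n|F)+H(T^n|Z^n,W^n)=n\rho+n(k-1)\log N.$$
Lemma 1 gives the claim. ∎

### B. Converse

For rvs in a finite abelian group, the Ruzsa distance is
$$d[A;B]=H(\tilde A-\tilde B)-\tfrac12H(A)-\tfrac12H(B),$$
where $\tilde A,\tilde B$ are independent copies of $A,B$. We use two known results.

**Fact 1** (*Entropic Balog–Szemerédi–Gowers lemma* [19], in the form of [13, Appendix A]): For jointly distributed $A,B$, the average over the value $s$ of $A+B$ of $d[(A|A+B=s);(B|A+B=s)]$ is at most
$$3I(A\wedge B)+2H(A+B)-H(A)-H(B).$$

**Fact 2** ([14, Theorem 1.3]): There is an absolute constant $C_0$, which we take to be an integer, with the following property. For rvs $A,B$ in a finite abelian group annihilated by $N$, some subgroup $\Gamma$ satisfies $d[A;U_\Gamma]\le C_0N^3d[A;B]$. Here $U_\Gamma$ is uniform on $\Gamma$.

In the next statement $F$ is arbitrary. It need not come from a protocol.

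**Proposition 1:** From $N$ and a rational $\eta>0$ one can compute $k$ and a rational $\delta>0$ with the following property. Let $F,K$ be finite-valued rvs, jointly distributed with $n$ repetitions of the source (2), such that
$$H(K|X^n,F)\le n\delta,\qquad H(K|Z^n,F)\le n\delta,\qquad H(K|Y^n,F)\ge n(\log kN-\delta).\tag{4}$$
Then
$$H(Y^n|Z^n,F)\le n\big[(k-1)\log N+\alpha(\psi)+\eta\big].$$

Theorem 2(b) follows from (1) with $K=K_2$, because
$$H(Y^n|Z^n,F)\ge H(K_1|Z^n,F)-H(K_1|Y^n,F).\tag{5}$$

*Proof of Proposition 1:* Put $\kappa=\log N$. Choose an integer $\ell\ge1$ and then a rational $\varepsilon>0$ such that
$$\beta:=\frac{2\kappa}{\ell}+2^\ell\varepsilon\le\frac{\eta}{6C_0N^3+4}.$$
Next choose $k\ge8\kappa/\varepsilon$. Finally choose $\delta\le\min\{\varepsilon,1/16\}$ such that
$$h(2\sqrt\delta)+2\sqrt\delta\,\log(kN^2)\le\varepsilon/2.\tag{6}$$

We drop the superscript $n$. Let $G=\mathbb Z_N^n\times\mathbb Z_N^n$, and let $\pi$ be the projection onto the first factor. Put
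$$x=\big((T_i^{(J_i)})_{i\le n},\ S\big),\qquad u(w)=(w,\psi(w)),\qquad z=x+u(W),$$
so that $Z=(J,z)$. Put $\Theta=(F,J,K)$. Let $W'$ be a conditionally independent copy of $W$ given $(X,\Theta)$, as in the copy argument of [20], and put $\Phi=(F,W,W')$.

*Step 1: $Z$ is nearly independent of $\Phi$.* The random index $J$ plays the role of the index gadget of communication complexity [21].

We may assume $H(Y|Z,F)\ge n(k-1)\kappa$, since otherwise there is nothing to prove. As $H(Y|Z,F)=H(T|Z,F)$, this gives $I(T\wedge F)\le n\kappa$. Hence $I(T\wedge\Phi)\le3n\kappa$.

By (4),
$$H(J,S|Y,F)=H(Z|Y,F)\ge H(K|Y,F)-H(K|Z,F)\ge n(\log kN-2\delta),$$
so $I(J,S\wedge T,W,F)\le2n\delta$. Also,
$$I(J,S\wedge W'|T,W,F)\le H(W'|T,F)-H(W'|X,\Theta)=I(W\wedge J,S,K|T,F)\le3n\delta.$$
Thus $I(J,S\wedge T,\Phi)\le5n\delta$, and $I(X\wedge\Phi)\le 3n\kappa+5n\delta\le4n\kappa$.

Let $i$ be uniform on $[n]$ and independent of everything else. Put $\Phi_*=(i,\Phi,X_1,\dots,X_{i-1})$, and let $J_*,T_*,S_*,x_*$ denote the $i$th letters. The chain rule gives
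$$I(J,x\wedge\Phi)\le nI(J_*,x_*\wedge\Phi_*),\qquad I(T_*\wedge\Phi_*)\le4\kappa,\qquad I(J_*,S_*\wedge T_*,\Phi_*)\le5\delta.$$
By Pinsker's inequality and coupling, there is a uniform pair $(J^\circ,S^\circ)$, independent of $(T_*,\Phi_*)$, that differs from $(J_*,S_*)$ with probability at most $2\sqrt\delta$. Put $x^\circ=(T_*^{(J^\circ)},S^\circ)$. The components of $T_*$ are independent, so
$$I(J^\circ,x^\circ\wedge\Phi_*)=\frac1k\sum_{j=1}^k I(T_*^{(j)}\wedge\Phi_*)\le\frac{4\kappa}k\le\frac\varepsilon2 .$$
Fano's inequality and (6) give $H(J_*,x_*|J^\circ,x^\circ)\le\varepsilon/2$. Hence $I(J,x\wedge\Phi)\le n\varepsilon$. Both $(J,x)$ and $(J,z)$ are uniform, and $z-x$ is a function of $\Phi$. Therefore
$$I(Z\wedge\Phi)\le n\varepsilon.\tag{7}$$

The pairs $(Y,Z)$ and $(X,W)$ determine each other. So (4) and (7) give
$$\begin{aligned}H(Y|Z,F)&=H(X|F)+H(W|X,F)-H(Z|F)\\&\le n(k-1)\kappa+H(W|X,\Theta)+2n\varepsilon.\end{aligned}\tag{8}$$
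It remains to bound $H(W|X,\Theta)$.

Since $\pi z$ is a function of $(Y,J)$, we have $H(K|\pi z,J,F)\ge H(K|Y,F)-H(J)\ge n(\kappa-\delta)$. Hence
$$H(z|\pi z,\Theta)=H(z,K|\pi z,J,F)-H(K|\pi z,J,F)\le2n\delta\le n\beta.\tag{9}$$

*Step 2: A random walk.* Put $z_0=z$ and $z_1=x+u(W')$. These have the same law given $\Theta$. For $l\ge1$, draw $z_{l+1}$ from $P_{z_1|z_0,\Theta}(\cdot\,|z_l,\Theta)$ using fresh randomness. Given $\Theta$, the sequence $z_0,z_1,\dots$ is a stationary Markov chain.

The increment $z_1-z_0$ is a function of $\Phi$. By (4) and (7),
$$I(z_0\wedge z_1-z_0|\Theta)\le I(Z\wedge\Phi)+H(K|Z,F)\le2n\varepsilon.$$
Given $\Theta$, any $t$ consecutive increments have joint entropy at most $tH(z_1-z_0|\Theta)$. Given also their starting point, their joint entropy is exactly $tH(z_1-z_0|z_0,\Theta)$. Therefore
$$I(z_s\wedge z_{s+t}-z_s|\Theta)\le2tn\varepsilon\qquad\text{for all }s\ge0,\ t\ge1.\tag{10}$$

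Let $g(t)=H(z_t-z_0|\Theta)$, which lies in $[0,2n\kappa]$. We pigeonhole over scales, as in the asymmetric Balog–Szemerédi–Gowers theorem [22]. Some $t\in\{1,2,4,\dots,2^{\ell-1}\}$ satisfies
$$g(2t)-g(t)\le2n\kappa/\ell.\tag{11}$$
Fix this $t$, and put
$$A=z_t-z_0,\qquad B=z_{2t}-z_t,\qquad\Theta'=(\Theta,A+B).$$
By the Markov property and (10), $I(A\wedge B|\Theta)\le I(z_t\wedge B|\Theta)\le2^\ell n\varepsilon$.

*Step 3: A subgroup.* By Fact 1 and (11), the Ruzsa distance between the conditional laws of $A$ and $B$ given $\Theta'$ has mean at most $3n\beta$. By Fact 2 there is a subgroup $\Gamma\le G$, depending on the value of $\Theta'$, with
$$\mathbb E\,d[(A|\Theta');U_\Gamma]\le3C_0N^3n\beta .$$
Let $\bar A$ be the coset $A+\Gamma$, and let $\Gamma_0=\Gamma\cap\ker\pi$. For each fixed value of $\Theta'$ we have
$$2d[A;U_\Gamma]=2H(\bar A)+\log|\Gamma|-H(A),\qquad H(\pi A)\le H(\bar A)+\log|\pi\Gamma|.$$
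Since $|\Gamma|=|\pi\Gamma|\,|\Gamma_0|$, these imply
$$H(\bar A)+\log|\Gamma_0|\le2d[A;U_\Gamma]+H(A|\pi A).$$
By (9), (10) and stationarity,
$$H(A|\pi A,\Theta')\le H(z_t|\pi z_t,\Theta)+I(z_0\wedge A|\Theta)\le2n\beta .$$
Averaging over $\Theta'$ gives
$$H(\bar A|\Theta')+\mathbb E\log|\Gamma_0|\le(6C_0N^3+2)n\beta.\tag{12}$$

*Step 4: A flat set.* Put $\Xi=(X,\Theta',z_t,\bar A)$. Given $(X,\Theta)$, the rv $W$ is independent of $(z_1,z_2,\dots)$. So $H(W|X,\Theta,z_t)=H(W|X,\Theta)$. Moreover, $(W,X,z_t)$ determines $A$, and $B$ is independent of $(W,X)$ given $(z_t,\Theta)$. By (10) and (11),
$$I(W\wedge A+B|X,\Theta,z_t)\le g(2t)-H(B|z_t,\Theta)\le n\beta.$$
Consequently,
$$H(W|X,\Theta)\le H(W|\Xi)+n\beta+H(\bar A|\Theta').\tag{13}$$

Now fix a value of $\Xi$. Then $u(W)=z_t-x-A$ lies in one coset of $\Gamma$. Since $N$ is squarefree, $\Gamma$ is a direct sum of vector spaces over the primes dividing $N$. Choosing a linear section of $\pi$ over each prime and extending it gives a matrix $L$ with $(a,La)\in\Gamma$ for all $a\in\pi\Gamma$. For any two possible values $w,\tilde w$ of $W$,
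$$\big(0,\ (\psi(w)-Lw)-(\psi(\tilde w)-L\tilde w)\big)\in\Gamma_0 .$$
So the support of $W$ is a union of at most $|\Gamma_0|$ flat sets. Hence
$$H(W|\Xi)\le n\alpha(\psi)+\mathbb E\log|\Gamma_0|.$$
With (12) and (13), this gives $H(W|X,\Theta)\le n\alpha(\psi)+(6C_0N^3+3)n\beta$. Substituting in (8) and using $2\varepsilon\le\beta$ completes the proof. ∎

## IV. Proof of Theorem 3

The plan is to force large flat sets to be described by permutations of the $n$ coordinates, and to make these permutations pass a prescribed test.

### A. Two ingredients

Let $\Omega$ be a finite set of words in the free group on a finite set $\Sigma$, and let $\mathcal P$ be a family of subsets of $\Omega$. Permutations $(\sigma_s)_{s\in\Sigma}$ of $[n]$ define an action with $\sigma_{vw}=\sigma_v\sigma_w$. Call $i\in[n]$ *good* if $\{w\in\Omega:\sigma_wi=i\}\in\mathcal P$.

**Fact 3** ([15, Section 7], which rests on [16]): There is an algorithm that maps a Turing machine $\mathsf M$ to $(\Sigma,\Omega,\mathcal P)$ and a rational $\lambda>0$ such that the following holds. If $\mathsf M$ halts, then in some action on a nonempty finite set every point is good. Otherwise, in every such action, at least a fraction $\lambda$ of the points are not good.

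In [15] this is stated for a *subgroup test*, a distribution on finitely many challenges, each of which inspects the stabilizer of a point on finitely many words. The test has a perfect finitely described strategy if $\mathsf M$ halts, and sofic value at most $1-\lambda$ otherwise. To obtain Fact 3, let $\Omega$ contain all inspected words, and let $\mathcal P$ consist of the subsets that pass every challenge of positive probability.

We may take $\Omega$ to contain the identity $1$ and to be closed under prefixes of reduced words. We may also assume $\mathcal P\neq\emptyset$, since otherwise $\mathsf M$ does not halt and we can output Example 1 with $\gamma=1$.

The second ingredient says that an affine map which often preserves the Boolean cube mostly copies coordinates. Aaronson and Nguyen [23] proved results of this type for real matrices and polynomially small probabilities. We need exponentially small probabilities.

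**Lemma 2:** Let $p$ be an odd prime, $L\in\mathbb Z_p^{n\times n}$ and $c\in\mathbb Z_p^n$. Suppose that $Lf+c\in\{0,1\}^n$ for at least $2^{n-\Delta}$ vectors $f\in\{0,1\}^n$. Then one can designate at most $15\Delta$ coordinates of $f$ and of $Lf+c$ such that, once their values are fixed, each coordinate of $Lf+c$ depends on at most one coordinate of $f$.

*Proof:* Let $t\ge0$ be maximal such that there are a set $I_0$ of $t$ rows and disjoint sets $I_1,I_2$ of $t$ columns for which both submatrices $L_1=L[I_0,I_1]$ and $L_2=L[I_0,I_2]$ are invertible.

Let $\mu(y)$ count the pairs $f_1,f_2\in\{0,1\}^t$ with $L_1f_1+L_2f_2=y$. For $j=1,2$, let $\mu_j(y)$ count the pairs $f_j,f_j'\in\{0,1\}^t$ with $L_j(f_j-f_j')=y$. Since $p$ is odd, $\sum_y\mu_j(y)^2=6^t$. By the Cauchy–Schwarz inequality,
$$\sum_y\mu(y)^2=\sum_y\mu_1(y)\mu_2(-y)\le6^t .$$
A second application shows that the sum of $\mu$ over any $2^t$ points is at most $12^{t/2}$. Fixing $f$ outside $I_1\cup I_2$, we get $2^{n-\Delta}\le2^{n-2t}12^{t/2}$. Hence $t\le\Delta/\log(2/\sqrt3)\le5\Delta$.

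Designate the coordinates $I_1\cup I_2$ of $f$ and the coordinates $I_0$ of $Lf+c$. Take a row outside $I_0$. For $j=1,2$, subtract from it a combination of the rows in $I_0$ to obtain a row $l_j$ that vanishes on $I_j$. Suppose that $l_1$ and $l_2$ were nonzero at distinct columns outside $I_1\cup I_2$. Adjoining the row and these columns would enlarge both invertible submatrices, contrary to maximality. So one of $l_1,l_2$ has at most one nonzero entry outside $I_1\cup I_2$, which proves the claim. ∎

### B. The construction

Let $Q=\mathcal P\times\{0,\dots,2|\Omega|\}$ be a set of *colors*, and let $\Omega_q\in\mathcal P$ denote the first component of $q\in Q$. Let $\mathcal V$ be the vector space over $\mathbb F_2$ with coordinates
$$a_{q,w}\ \ (q\in Q,\ w\in\Omega),\qquad b,\qquad b_s\ \ (s\in\Sigma).$$
Write $a_q=a_{q,1}$ and $r=\sum_q a_q$. A *rule* $g\leftarrow f$ is an ordered pair of linear forms on $\mathcal V$. We use the following rules, for all admissible indices.

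- (R0) $0\leftarrow f$, for every coordinate $f$.
- (R1) $a_{q,w}\leftarrow r$ and $a_q+r\leftarrow r$.
- (R2) $b_s\leftarrow b$ and $b\leftarrow b_s$.
- (R3) $a_{q,vs}+b_s\leftarrow a_{q,v}+b$, whenever $s\in\Sigma$ and $v,vs\in\Omega$.
- (R4) $a_q+a_{q,w}\leftarrow0$, for $w\in\Omega_q$.
- (R5) $a_q\leftarrow a_q+a_{q,w}$, for $w\in\Omega\setminus\Omega_q$.

List the rules as $g_e\leftarrow f_e$, $e\in[m]$. Choose distinct odd primes $p_e$, let $N=\prod_ep_e$, and identify $\mathbb Z_N$ with $\prod_e\mathbb Z_{p_e}$. Reading bits as the residues $0$ and $1$, define for $\xi\in\mathcal V$
$$\iota(\xi)=(f_e(\xi))_{e\in[m]},\qquad D=\iota(\mathcal V),\qquad\psi(\iota(\xi))=(g_e(\xi))_{e\in[m]} .$$
By (R0), $\iota$ is injective, so $\psi$ is well defined. We identify $D^n$ with $\mathcal V^n$. Applied to an element of $\mathcal V^n$, a form $f$ gives a vector $f=(f(i))_{i\le n}\in\{0,1\}^n$.

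By the Chinese remainder theorem, a set is flat exactly when, for every $e$, the vector $g_e$ is an affine function of the vector $f_e$ over $\mathbb Z_{p_e}$ on that set.

### C. The halting case

Take an action on $[n]$ in which every point is good. The graph joining $i$ to each $\sigma_wi\ne i$, $w\in\Omega$, has degree at most $2|\Omega|$. So there is a coloring $\chi:[n]\to Q$ in which adjacent points have different colors and $\Omega_{\chi(i)}=\{w\in\Omega:\sigma_wi=i\}$.

Consider the linear code in $\mathcal V^n$ in which $r,b\in\mathbb F_2^n$ are arbitrary and
$$a_{q,w}(i)=\mathbf 1\{\chi(\sigma_wi)=q\}\;r(\sigma_wi),\qquad b_s(i)=b(\sigma_si).$$
This is consistent with $r=\sum_qa_q$, and the code has $2^{2n}$ elements.

We claim that, for every rule $g\leftarrow f$ and every $i$, either $g(i)=0$ throughout the code or $g(i)=f(i')$ throughout the code for some $i'$.

- For (R0)–(R2) this is immediate, and for (R3) we take $i'=\sigma_si$.
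- For (R4), if $i$ or $\sigma_wi$ has color $q$, then $\sigma_wi=i$ and the two terms cancel. Otherwise both terms vanish.
- For (R5), if $\chi(i)\neq q$ then $a_q(i)=0$. If $\chi(i)=q$, then $\sigma_wi$ has another color, so $a_{q,w}(i)=0$ and we take $i'=i$.

On each coset of the code, therefore, $g(i)$ is a constant, or $f(i')$, or $1-f(i')$. All of these are affine over every $\mathbb Z_p$. So the cosets are flat, which proves (a). For later use, note that the $i$th row of the resulting matrix $L$ is supported on at most $m$ positions, and these positions do not depend on the coset.

### D. The non-halting case

Let $\mathcal A\subseteq\mathcal V^n$ be nonempty and flat. By (R1) and (R2), an element of $\mathcal A$ is determined by $(r,b)$. So $|\mathcal A|=2^{2n-\Delta}$ with $\Delta\ge0$. We construct an action on $[n]$ in which all but a constant multiple of $\Delta$ points are good.

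*Step 1: Coordinates are copied.* For each rule $g\leftarrow f$ in (R1)–(R3), an element of $\mathcal A$ is determined by $f$ together with one of $r,b$. So $f$ takes at least $2^{n-\Delta}$ values on $\mathcal A$, and Lemma 2 applies. Fix all the designated bits, for all these rules, to their most frequent joint value. This leaves a subset $\mathcal A'$ with
$$|\mathcal A'|\ge2^{2n-\Delta'},\qquad\Delta'=16m\Delta.$$
For $\mathbb F_2$-valued functions, write $y\equiv y'$ if $y+y'$ is constant on $\mathcal A'$. Then for each rule in (R1)–(R3) and each $i$,
$$g(i)\equiv0\quad\text{or}\quad g(i)\equiv f(i')\ \text{ for some }i'.\tag{14}$$

Call the $2n$ functions $r(i),b(i)$ *roots*. A *relation* is a set of roots whose sum is $\equiv0$. The roots separate the points of $\mathcal A'$, so the relations form a vector space of dimension at most $\Delta'$. Call a root *spoiled* if it occurs in a relation with at most four terms. The span of these short relations has a basis consisting of short relations. Hence at most $4\Delta'$ roots are spoiled.

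By (14), each $a_{q,w}(i)$ is equivalent to $0$ or to some $r(j)$, and each $b_s(i)$ is equivalent to $0$ or to some $b(j)$.

*Step 2: The permutations.* The vector $b_s$ takes at least $2^{n-\Delta'}$ values on $\mathcal A'$. So at least $n-\Delta'$ of its coordinates are nonconstant and pairwise inequivalent. Hence there is a permutation $\sigma_s$ with $b_s(i)\equiv b(\sigma_si)$ for all but at most $\Delta'$ points $i$. These permutations define our action.

Suppose that $b_s(i)\equiv b(\sigma_si)$ and that this root is not spoiled. This excludes at most $5\Delta'$ points. By (14) for (R3), the function $a_{q,vs}(i)+b(\sigma_si)$ is equivalent to $0$ or to some $a_{q,v}(i')+b(i')$. Unless the second case holds with $i'=\sigma_si$, we get a relation with at most four terms that contains $b(\sigma_si)$. Thus
$$a_{q,vs}(i)\equiv a_{q,v}(\sigma_si)\qquad\text{for all }q\text{ and all }v\text{ with }v,vs\in\Omega.$$
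We now induct on the length $|w|$ of a word $w\in\Omega$, reading this equivalence backwards for a letter $s^{-1}$. We find that, for all but at most $5|w|\Delta'$ points $i$,
$$a_{q,w}(i)\equiv a_q(\sigma_wi)\qquad\text{for all }q.\tag{15}$$
Let $E$ be the set of $i$ such that, for some $w\in\Omega$, either (15) fails or $r(\sigma_wi)$ is spoiled. Since $|w|\le|\Omega|$, we have $|E|\le9|\Omega|^2\Delta'$.

*Step 3: The colors.* If $r(i)$ is not spoiled, then for every $q$,
$$a_q(i)\equiv0\quad\text{or}\quad a_q(i)\equiv r(i).\tag{16}$$
Indeed, each of $a_q(i)$ and $a_q(i)+r(i)$ is equivalent to $0$ or to a root. If neither root were $r(i)$, adding the two would give a relation with at most three terms that contains $r(i)$.

For $i\notin E$ we have $\sum_qa_q(i)=r(i)\not\equiv0$. So we can choose a color $\chi(i)$ with $a_{\chi(i)}(i)\equiv r(i)$.

*Step 4: Words in $\Omega_q$ fix points of color $q$.* Let $i\notin E$, $q=\chi(i)$ and $w\in\Omega_q$. By (R4) and (15),
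$$r(i)\equiv a_q(i)\equiv a_{q,w}(i)\equiv a_q(\sigma_wi).$$
By (16), the right side is equivalent to $0$ or to $r(\sigma_wi)$. Since $r(i)$ is not spoiled, $\sigma_wi=i$.

*Step 5: The other words rarely do.* For $q\in Q$ and $w\in\Omega\setminus\Omega_q$, put
$$I=\{i\notin E:\ \chi(i)=q,\ \sigma_wi=i\},\qquad y=a_q+a_{q,w}.$$
For $j\notin E$, (15) gives $y(j)\equiv a_q(j)+a_q(\sigma_wj)$. If $\sigma_wj=j$, this is constant. Otherwise, by (16), it is a function of $r(j)$ and $r(\sigma_wj)$. In that case neither index lies in $I$, because $\sigma_w$ moves both.

So on $\mathcal A'$ the vector $y$ is determined by $(r(j))_{j\notin I}$ and $(y(j))_{j\in E}$. By (R5), $y$ determines $a_q$, and hence $(r(i))_{i\in I}$. It follows that $|\mathcal A'|\le2^{2n-|I|+|E|}$, so $|I|\le\Delta'+|E|$.

A point $i$ outside $E$ and outside all the sets $I$ is fixed by exactly the words in $\Omega_{\chi(i)}$ among those of $\Omega$, so it is good. By Fact 3,
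$$\lambda n\le|E|+|Q||\Omega|\,(\Delta'+|E|)\le19|Q||\Omega|^3\cdot16m\Delta .$$
This proves (b) with $\gamma=\lambda/(304\,m|Q||\Omega|^3)$. ∎

## V. Proofs of Theorem 1 and the Corollaries

Given $\mathsf M$, compute $(N,D,\psi,\gamma)$ by Theorem 3. Compute $k$ and $\delta$ by Proposition 1 with $\eta=\gamma/2$, and decrease $\delta$ if necessary so that $\delta\le\gamma/2$. Put
$$\rho_1=(k-1)\log N+2,\qquad\rho_2=\log kN,\qquad\rho=\rho_1+\rho_2 .$$
By Theorems 2 and 3, the pair $(\rho_1,\rho_2)$ is achievable for the source (2) if $\mathsf M$ halts, and is at distance at least $\delta$ from $\mathcal C_{PK}$ otherwise. It remains to equalize the two rates, make the pmf positive and enlarge the gap.

Add independent uniform rvs $P_1$ and $P_2$, with $kN$ and $4N^{k-1}$ values. Their entropies are $\rho_2$ and $\rho_1$. Give $P_1$ to $\mathcal X$ and $\mathcal Y$, and give $P_2$ to $\mathcal X$ and $\mathcal Z$. Then, with probability $\theta$, replace the whole triple of observations by an independent uniform element of the product of the three alphabets. Call the result $(\tilde X,\tilde Y,\tilde Z)$.

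Let $\Lambda$ be the size of that product alphabet. Choose a rational $\theta>0$ such that $\theta'=(m+1)\theta\le1/2$ and
$$\omega:=h(\theta')+\theta'\log\Lambda\le\delta/12.$$
By Fano's inequality, a terminal's observations before and after the replacement have conditional entropy at most $\omega$ per letter given each other.

*Suppose that $\mathsf M$ does not halt.* We claim that $C_{\rm sym}\le\rho-\delta/2$ for the new source. Otherwise, take protocols satisfying (1) with $R_1=R_2=\rho-\delta/2$. Put $F=(\mathbf F,P_1^n,P_2^n)$, and let $X^n,Y^n,Z^n$ be the underlying sequences from (2).

Each of $H(K_1|Y^n,F)$, $H(K_2|X^n,F)$ and $H(K_2|Z^n,F)$ is at most $n\omega+o(n)$. Also,
$$H(K_2|Y^n,F)\ge H(K_2|\tilde Y^n,\mathbf F)-n\omega-H(P_2^n)\ge n(\rho_2-\delta/2-\omega)-o(n),$$
and in the same way $H(K_1|Z^n,F)\ge n(\rho_1-\delta/2-\omega)-o(n)$. So (4) holds with $K=K_2$ for large $n$. Proposition 1 and (5) give
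$$\rho_1-\delta/2-2\omega\le\rho_1-\gamma/2 .$$
This is impossible, since $\delta/2+2\omega<\delta\le\gamma/2$.

*Suppose that $\mathsf M$ halts.* Use the length $n$ and the partition from Section IV-C. Let $F$ name the coset containing the $W$-component of $\tilde Y^n$, with affine map $(L,c)$. Let $U$ be the $(T,P_1)$-component of $\tilde Y^n$. Then $H(U|\tilde X^n,F)\le n\omega$. Since $H(F)\le n(\log|D|-2)$,
$$H(U|\tilde Z^n,F)\ge H(T^n,P_1^n|Z^n,P_2^n)-2n\omega-H(F)\ge n(\rho-2\omega).$$

Let $V$ be $(J^n,\,z''-Lz',\,P_2^n)$ as computed from $\tilde Z^n$. Let $V^\circ$ be $(J^n,\,S^n-Lx'+c,\,P_2^n)$ as computed from the rvs before replacement, with the same $L$ and $c$. As in (3), their $i$th letters agree unless letter $i$, or one of at most $m$ other fixed letters, was replaced. So $H(V|V^\circ)$ and $H(V^\circ|V)$ are at most $n\omega$.

The triple $(J^n,S^n,P_2^n)$ is independent of $(\tilde Y^n,T^n)$, so $H(V^\circ|\tilde Y^n)=n\rho$. Also $V^\circ$ is a function of $(X^n,P_2^n,F)$. Hence
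$$H(V|\tilde Y^n)\ge n(\rho-\omega),\qquad H(V|\tilde X^n,F)\le2n\omega .$$
Lemma 1 gives $C_{\rm sym}\ge\rho-3\omega\ge\rho-\delta/4$.

Finally, output the pmf of $j=\lceil12/\delta\rceil$ repetitions of $(\tilde X,\tilde Y,\tilde Z)$. It is rational and strictly positive. Compute an integer $\nu$ between $j(\rho-\delta/2)$ and $j(\rho-\delta/2)+2$. By Remark 3, this proves Theorem 1. ∎

*Proof of Corollary 1:* With at most one PK, the region is given by the single-letter formulas of [2]–[4] and [6], [7]. Any two PKs share a terminal, and projecting the region onto their rates gives $\mathcal C_{PK}$, up to relabeling. An approximation of the region would thus give one of $C_{\rm sym}$, and decide the halting problem. ∎

*Proof of Corollary 2:* Give $X$ to the terminals in both groups, $Y$ to those in the first group only, $Z$ to those in the second only, and a constant to all others. The projection of the region onto the rates of these two groups is $\mathcal C_{PK}$. ∎

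*Proof of Corollary 3:* In Theorem 1, the pair $(\nu+1,\nu+1)$ is not achievable exactly when $\mathsf M$ does not halt, and non-halting is not semidecidable. A finite-letter characterization would make non-achievability semidecidable. Indeed, a pair would be excluded exactly when a computable continuous function, the largest violation of the constraints, has a positive minimum over a compact simplex. A search over finer and finer grids detects this. ∎

## VI. Discussion

For three terminals, the problem of one SK and one PK, posed in [6] and solved in [7], is as far as a general formula can go. Once a second PK is required, every effective family of outer bounds fails to exclude some unachievable rate pair, for some source.

Interaction is not the cause. For the source (2), the good protocols consist of a single message from $\mathcal Y$. What cannot be bounded in advance is the number of source letters that this message must link together.

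Our alphabets grow with the machine $\mathsf M$, so formulas for small alphabets or structured classes of sources remain possible. The proof also does not decide whether the sum capacity $\max(R_1+R_2)$ is computable. Finally, for four or more terminals, Corollary 2 leaves open the families in which any two groups are nested or disjoint.
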